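\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dif}{\mathrm d}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Neg}{O(e^{-c\beta^3})}
\DeclareMathOperator{\Tr}{Tr}
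\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{Polyakov's mass gap for lattice Yang--Mills--Higgs\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional lattice Yang--Mills--Higgs model with the Villain action and a Higgs field in a regular adjoint orbit, known as the Georgi--Glashow model. The gauge group is broken only to a maximal torus, so the Higgs mechanism leaves the photons massless. Polyakov predicted that monopoles nevertheless give the theory a mass, which is exponentially small in the inverse coupling $\beta$.

We prove this for $SO(N)$, $U(N)$ and every compact, simple, simply connected group, when $\beta$ is large and the Higgs parameter is at least a fixed power of $\beta$. The periodic measures converge, all bounded local observables cluster exponentially, and the mass gap equals Polyakov's explicit value up to a factor $1+O(1/\beta)$.

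The proof rewrites the model, on a torus slightly larger than the correlation length, as a log-concave measure for the dual photon. Langevin dynamics compares this torus with its double, and reflection positivity carries the estimate to infinite volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $G$ be a compact Lie group with Lie algebra $\fg$. The Euclidean Yang--Mills--Higgs (YMH) model describes a connection $A$ and a Higgs field $\Phi$ through the formal measure
\[
\exp\Big(-\int \tfrac\beta2|F_A|^2+\kappa|\dif_A\Phi|^2\Big)\,\dif A\,\dif\Phi ,
\]
where $\Phi$ takes values in a space $M$ on which $G$ acts. A basic question about its lattice versions is whether they have a \emph{mass gap}, that is, whether correlations decay exponentially.

For non-abelian $G$ on $\Z^d$ with $d\ge3$, the classical results cover two situations \cite{OS78,Sei82}. One is strong coupling, where $\beta$ is small. The other is complete symmetry breaking, where the stabilizer of a Higgs value is trivial and a large $\kappa$ gives a mass to every component of the gauge field. Shen, Zhu and Zhu \cite{SZZ24} treated the first situation by Langevin dynamics, for several targets $M$ and uniformly in the rank of $G$. They ask about large $(\beta,\kappa)$, and they point out that it is unclear how to proceed when the symmetry breaking is incomplete.

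The standard example which lies outside both situations is the Georgi--Glashow model. Here $M$ is the adjoint orbit of a regular element of $\fg$. For $G=SO(3)$ this is the sphere $\mathbb S^2$. The stabilizer is a maximal torus $T$. The components of $A$ orthogonal to $T$, called $W$ bosons, become massive. The components along $T$ are photons, and they stay massless to all orders in $1/\beta$.

Polyakov \cite{Pol77} argued that in three dimensions the theory has a mass gap all the same. Magnetic monopoles form a dilute plasma, and its Debye screening gives the photons a mass of size $e^{-c\beta}$. This is the best known mechanism by which a weakly coupled non-abelian gauge theory acquires a non-perturbative mass. The purpose of this paper is to prove it on the lattice, together with the value of the mass.

\subsection{Main results}

Throughout, $G$ is either compact, simple and simply connected, with an invariant inner product on $\fg$, or it is $SO(N)$ or $U(N)$, with a multiple of the Hilbert--Schmidt inner product. Let $\ft$ be the Lie algebra of $T$ and let $r=\dim\ft$. Magnetic charges lie in the lattice
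\[
\Gamma=\{q\in\ft:\ e^q=1\}.
\]
Let $\cR$ be the set of its shortest non-zero vectors and $\varrho$ their length. The \emph{Villain weight} is the class function $w$ on $G$ given on $T$ by
\begin{equation}\label{e:w}
w(e^\theta)=c_\beta\sum_{q\in\Gamma}e^{-\beta|\theta+q|^2/2},\qquad \theta\in\ft ,
\end{equation}
where $c_\beta$ is a normalization constant. Fix a non-zero regular element $X\in\ft$ and let $M$ be its adjoint orbit. On a three-dimensional discrete torus $\Lambda$, with $Q_e\in G$ on the edges and $\Phi_x\in M$ on the vertices, the model is
\begin{equation}\label{e:mu}
\dif\mu_\Lambda=Z_\Lambda^{-1}\prod_p w(Q_p)\prod_{e=(x,y)}e^{-\kappa|Q_e\Phi_yQ_e^{-1}-\Phi_x|^2}\prod_e\dif Q_e\prod_x\dif\Phi_x .
\end{equation}
Let $g_0=(-\Delta)^{-1}(0,0)=0.2527\ldots$ be the value at the origin of the Green function of $\Z^3$. The monopole activity $z$ and Polyakov's mass $m_{\rm P}$ are
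\begin{equation}\label{e:mP}
z=e^{-\beta\varrho^2g_0/2},\qquad m_{\rm P}^2=a\beta z,\qquad\text{where }\ a=|\cR|\varrho^2/r .
\end{equation}

Given an infinite volume measure, we define its mass gap $\mathfrak m(\beta,\kappa)$ as the supremum of all $E$ with the following property: for all bounded local observables $\cF,\cF'$, the covariance of $\cF$ and the translate of $\cF'$ by $te_3$ is $O(e^{-Et})$ as $t\to\infty$.

\begin{theorem}[Mass gap]\label{main}
There is an absolute constant $b$, and there are constants $\beta_0,C$ depending on $G$ and $M$, such that the following holds for all $\beta\ge\beta_0$ and $\kappa\ge\beta^b$.

(1) As the side of the cubic torus $\Lambda$ tends to infinity, $\mu_\Lambda$ converges to a measure $\mu$.

(2) If the supports of two bounded local observables $\cF,\cF'$ are separated by a slab of width $d$ orthogonal to a coordinate axis, then
\[
|\Cov_\mu(\cF,\cF')|\le\|\cF\|_\infty\|\cF'\|_\infty\,e^{-(1-C/\beta)m_{\rm P}d}.
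\]

(3) This rate is asymptotically exact:
\[
\Big|\frac{\mathfrak m(\beta,\kappa)}{m_{\rm P}}-1\Big|\le\frac C\beta .
\]
\end{theorem}

For example, take $G=SO(3)$ and $M=\mathbb S^2$, and let a rotation by a small angle $\theta$ be at distance $|\theta|$ from the identity. Then
\[
\mathfrak m(\beta,\kappa)=\sqrt{8\pi^2\beta}\;e^{-\pi^2g_0\beta}\,\big(1+O(1/\beta)\big).
\]
To our knowledge, Theorem~\ref{main} is the first proof of Polyakov's mass gap for a non-abelian gauge group. The observables in (2) need not be gauge invariant. The bound from above in (3) is obtained from a gauge invariant observable, the magnetic field \eqref{e:B}.

\begin{remark}
We do not treat the Wilson action or the heat kernel action. The condition $\kappa\ge\beta^b$ makes the core of a monopole as small as a lattice cell, so the regime $\kappa\ll\beta$, which is relevant for the interacting continuum limit, is not covered. We have not optimized $b$. The constants depend on $G$, and (1) concerns periodic boundary conditions only.
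\end{remark}

We now describe the proof. There are two difficulties. First, the $W$ bosons are only polynomially rare in $\beta$, while a correlation volume is exponentially large. The model is therefore not close to an abelian one on the scale that matters. Second, the effective potential of the dual photon is periodic, so it is not convex, and in infinite volume the dual photon has domain walls.

We deal with both by working on a torus of side $L\approx\beta^2/m_{\rm P}$. Since $L\le e^{C\beta}$, any local event of probability $e^{-c\beta^3}$ can be discarded there. On this torus we integrate out the $W$ bosons, the monopoles and the short-range part of the gauge field by polymer expansions. What remains is a real, finite range action for the dual photon, and it is uniformly convex outside a negligible set. Since $m_{\rm P}L\approx\beta^2$ is much larger than $\log L$, crude estimates on the Langevin dynamics then give the sharp size of the finite volume correction to $\log Z_\Lambda$. In summary:
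\[
\left.
\begin{aligned}
\text{expansions and duality (Prop.~\ref{p:dual})}&\\
\text{convexity (Lemma~\ref{l:hess})}&\\
\text{Langevin dynamics (Prop.~\ref{p:fs})}&
\end{aligned}\right\}
\Longrightarrow\ \frac{Z_{2L}}{Z_L^8}\approx1\
\overset{\text{Prop.~\ref{p:crit}}}{\Longrightarrow}\ \text{mass gap}.
\]
The upper bound on the mass comes from computing the two-point function of the magnetic field in the same representation.

\subsection{Related results, literature, and discussions}

\subsubsection{Strong coupling and complete symmetry breaking}
The phase diagram of lattice Higgs models was described in \cite{FS79}. For complete symmetry breaking at weak coupling, Chatterjee and Yakir \cite{CY25} proved a mass gap for $U(1)$ with $\kappa/\beta$ arbitrarily small, and massive Gaussian scaling limits were constructed in \cite{Cha24,RYZ26}. In these works the mass is already present in the quadratic part of the action. For pure gauge theory, Shen \cite{She26} proved a mass gap when some plaquette directions have arbitrary coupling and the others are strongly coupled. Misumi \cite{Mis26} treats $SU(2)$ at weak coupling with two compact directions and a 't~Hooft flux.

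\subsubsection{Abelian gauge theory and Debye screening}
The closest earlier work is that of G\"opfert and Mack \cite{GM82}. For the pure $U(1)$ theory with the Villain action in three dimensions, they proved the area law, and they showed that at weak coupling the theory scales to a free field of mass \eqref{e:mP}. They build on the work of Brydges and Federbush on Debye screening \cite{Bry78,BF80}, and on the duality of \cite{BMK77}. The area law for the $U(1)$ Wilson action was recently obtained in \cite{Tom26}.

We take from \cite{Bry78,GM82} the idea of expanding the short-range part of the Coulomb interaction and representing the rest by a dual photon. Their second, infinite volume expansion is replaced here by convexity on one torus.

The weight \eqref{e:w} goes back to Onofri \cite{Ono81} for unitary groups. In our regime all shortest monopoles have the same activity to leading order, as in the semi-abelian theories of \cite{NTU21}.

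\subsubsection{Finite size criteria and convexity}
The doubling criterion in Section~\ref{s:crit} is not new. It appears in two dimensions in \cite[Section~2]{OAI26}, and higher-dimensional versions are in \cite{Gro26}. We prove the form that we need. The use of Langevin dynamics for convex gradient models follows \cite{NS97}, and the weighted estimates follow Combes and Thomas \cite{CT73}.

\medskip
\noindent{\bf Structure of the paper.}
Section~\ref{s:not} fixes notation and collects background. Section~\ref{s:crit} contains the finite size criterion. In Section~\ref{s:dual} we derive the effective action of the dual photon, and in Section~\ref{s:conv} we study it by convexity and dynamics. Theorem~\ref{main} is proved in Section~\ref{s:gap}.

\section{Notation and definitions}\label{s:not}

\subsection{Lattice Yang--Mills--Higgs model}

The torus is $\Lambda=\prod_{i=1}^3\Z/L_i\Z$, and $V=L_1L_2L_3$. In \eqref{e:mu}, $Q_p$ is the ordered product of the edge variables around the plaquette $p$, and $\dif Q_e$, $\dif\Phi_x$ are the invariant probability measures. The measure is invariant under the gauge transformations $Q_e\mapsto g_xQ_eg_y^{-1}$, $\Phi_x\mapsto g_x\Phi_xg_x^{-1}$.

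We realize $G$ as a group of unitary matrices. For a plaquette $p$ with base point $x$, the \emph{magnetic field} is the gauge invariant observable
\begin{equation}\label{e:B}
B_p=\tfrac12\Tr\big(\Phi_x(Q_p-Q_p^{-1})\big)\in\R .
\end{equation}

The dual torus $\Lambda^*$ has the cubes of $\Lambda$ as vertices. We identify each plaquette with the positively oriented dual edge crossing it, and orient the plaquette accordingly. On $\Lambda^*$, $\nabla$ is the lattice gradient and $-\Delta=\nabla^*\nabla$. For fields, $|\cdot|$ and $\ip{\cdot,\cdot}$ denote the $\ell^2$ norm and the corresponding bilinear form.

\subsection{Some Lie theoretic background}

Let $\Gamma^*=\{n\in\ft:\ip{n,q}\in2\pi\Z\text{ for all }q\in\Gamma\}$ be the character lattice of $T$. By Poisson summation we may choose $c_\beta$ so that
\begin{equation}\label{e:wF}
w(e^\theta)=\sum_{n\in\Gamma^*}e^{-|n|^2/2\beta}e^{i\ip{n,\theta}}.
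\end{equation}
For our groups, $\Gamma$ is either $2\pi$ times the coroot lattice, in which case $\cR$ corresponds to the short coroots, or a multiple of $\Z^r$. In both cases $\cR$ generates $\Gamma$, and $\sum_{q\in\cR}\ip{q,y}^2=a|y|^2$. For simple $G$ the last identity follows from the irreducibility of the Weyl group. Hence
\begin{equation}\label{e:V}
\cV(y):=\sum_{q\in\cR}\big(1-\cos\ip{q,y}\big)\ge c\,\dist(y,\Gamma^*)^2,\qquad \Hess\cV(0)=a\,\mathrm{Id}.
\end{equation}
We also use the Chevalley involution. It is an isometric automorphism of $G$ which acts on $T$ by inversion, and so it preserves $w$.

\begin{lemma}\label{l:w}
The function $w$ is positive and positive definite, and it extends holomorphically to the complexification $G_\C$. There is $c>0$ such that, for $\beta\ge1$, the function $\log w$ is holomorphic with gradient at most $C\beta$ on
\[
\{ge^A:\ g\in G,\ A\in\fg_\C,\ |A|<c/\beta\}.
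\]
\end{lemma}

\begin{proof}
Let $\rho_+$ be half the sum of the positive roots. By \eqref{e:wF} and Weyl's character and denominator formulas, the coefficient in $w$ of the character with highest weight $\lambda$ is
\[
\sum_{\pi}\sgn(\pi)\,e^{-|\lambda+\rho_+-\pi\rho_+|^2/2\beta}
=e^{-(|\lambda+\rho_+|^2+|\rho_+|^2)/2\beta}\prod_{\alpha>0}2\sinh\frac{\ip{\lambda+\rho_+,\alpha}}{2\beta}>0 .
\]
Here $\pi$ runs over the Weyl group. These coefficients have Gaussian decay, which proves the first sentence.

Let $g$ be conjugate to $e^\theta$. Holomorphic class functions on $G_\C$ factor through the quotient of $T_\C$ by the Weyl group \cite[\S6]{Ste65}, and paths in a quotient by a finite group can be lifted. So there is a continuous path $\theta(t)\in\ft_\C$, $0\le t\le1$, starting at $\theta$, such that $ge^{tA}$ and $e^{\theta(t)}$ have the same characters.

For every weight $\lambda$ of our matrix representation, $e^{i\ip{\lambda,\theta(t)}}$ is an eigenvalue of $ge^{tA}$. Since $g$ is unitary, this eigenvalue lies in the union of the discs of radius $C|A|$ around the eigenvalues of $g$. By continuity it stays in one component of that union. The weights span $\ft$, and so $|\theta(1)-\theta|\le C|A|$.

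Passing from $\theta$ to $\theta(1)$ therefore changes the term $q$ of \eqref{e:w} by a relative amount at most $e^{C\beta|A|(1+|\theta+q|)}-1$. Under the probability weights proportional to $e^{-\beta|\theta+q|^2/2}$, the exponential moments of $|\theta+q|$ are bounded uniformly in $\theta$ and $\beta\ge1$. Thus $|w(ge^A)/w(g)-1|\le\frac12$ for $|A|\le c/\beta$. Cauchy's estimate, with a smaller $c$, finishes the proof.
\end{proof}

\subsection{Scales and standard estimates}

From now on $m=m_{\rm P}$, $\kappa\ge\beta^b$, and $\beta$ is large. We set
\begin{equation}\label{e:scales}
\begin{gathered}
\eta=\beta^{2-b/2},\qquad \delta=\beta^{-10},\qquad \ell=\lceil\beta^{40}\rceil,\qquad R=\beta^{44},\\
\ell_*=\lfloor1/(\beta m)\rfloor,\qquad L=\lceil\beta^2/m\rceil .
\end{gathered}
\end{equation}
Except in Section~\ref{s:crit}, all sides of $\Lambda$ lie in $[L,4L]$. Note that $e^{c\beta}\le L\le e^{C\beta}$, so powers of $L$ can be absorbed in $\Neg$, and that
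\begin{equation}\label{e:zV}
c\beta^3L\le zV\le C\beta^3L .
\end{equation}

Constants $c,C$ depend only on $G$, $M$ and $b$. The symbol $\eps$ stands for $\eta$ times a power of $\beta$ whose exponent is an absolute constant, independent of $b$. This exponent may increase from line to line. We fix $b$ so large that each of the finitely many occurrences of $\eps$ is at most $\beta^{-50}$.

A \emph{site} is a vertex or an edge of $\Lambda^*$, placed at its midpoint. Distances are in the sup norm. A set of sites is \emph{linked} if it is connected when sites at distance at most $10\ell$ are declared adjacent. At most $(C\ell^3)^{n-1}$ linked sets of $n$ sites contain a given site.

Consider a countable family of polymers $\gamma$. Each has a linked support and a size $|\gamma|$ which is at least the cardinality of the support. Two polymers are compatible if their supports are at distance more than $10\ell$. Given activities $\zeta_\gamma\in\C$, let $\Xi$ be the sum of $\prod\zeta_\gamma$ over all compatible collections. Let $\mathfrak u$ denote the Ursell functions.

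\begin{lemma}\label{l:KP}
Suppose that $|\zeta_\gamma|\le\bar\zeta_\gamma$, and that $\sum_{\gamma\ni\mathsf x}\bar\zeta_\gamma e^{5|\gamma|}\le\eps$ for every site $\mathsf x$. Then
\[
\log\Xi=\sum_{n\ge1}\frac1{n!}\sum_{\gamma_1,\dots,\gamma_n}\mathfrak u(\gamma_1,\dots,\gamma_n)\prod_i\zeta_{\gamma_i}
\]
converges absolutely, and for every $\gamma$
\begin{equation}\label{e:KP}
\sum_{n\ge1}\frac1{n!}\sum_{\gamma_1,\dots,\gamma_n}|\mathfrak u(\gamma,\gamma_1,\dots,\gamma_n)|\prod_i\bar\zeta_{\gamma_i}e^{2|\gamma_i|}\le e^{\eps|\gamma|}-1 .
\end{equation}
In particular $|\log\Xi|\le V$ and $|\partial\log\Xi/\partial\zeta_\gamma|\le e^{|\gamma|}$. Deleting all polymers which are incompatible with one of $\gamma_1,\dots,\gamma_k$ changes $\log\Xi$ by at most $\sum_i|\gamma_i|$.
\end{lemma}

This is the Koteck\'y--Preiss theorem \cite{KP86}, in the form of \cite[Theorem~5.4]{FV17}. It is applied to the weights $\bar\zeta_\gamma e^{2|\gamma|}$, with the function $C\ell^3\eps|\gamma|$.

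We also use four facts about a probability measure proportional to $e^{-H}$ on a Euclidean space, where $\Hess H\ge\mathcal B$ for a constant matrix $\mathcal B>0$. See \cite{BL76,BGL14}.
\begin{itemize}
\item Brascamp--Lieb: $\Var(f)\le\E\ip{\partial f,\mathcal B^{-1}\partial f}$.
\item Concentration: $\PP(f-\E f>t)\le e^{-t^2/2}$ if $f$ is $1$-Lipschitz for the norm $\ip{\cdot,\mathcal B\,\cdot}^{1/2}$.
\item Cram\'er--Rao: the covariance matrix is at least $(\E\Hess H)^{-1}$.
\item Pr\'ekopa: marginals of log-concave functions are log-concave.
\end{itemize}

\section{Transfer operator and a finite size criterion}\label{s:crit}

In this section the sides of the torus are arbitrary. Write $Z(n_1,n_2,n_3)$ for the partition function. It is a symmetric function of the sides, and
\[
Z(n_1,n_2,n_3)=\Tr\cT^{n_3},
\]
where the transfer operator $\cT$ acts on functions of the fields in an $n_1\times n_2$ slice.

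Up to multiplication on both sides by a positive function, $\cT$ is the product of the projection on gauge invariant functions and the operator with kernel
\[
\prod_ew(Q_eQ_e'^{-1})\prod_xe^{-\kappa|\Phi_x-\Phi_x'|^2}.
\]
The two factors commute, and the second is positive semidefinite by Lemma~\ref{l:w}. So $\cT$ is positive semidefinite. Its kernel is continuous and positive, and it is of trace class by Mercer's theorem. Let $\lambda_0>\lambda_1\ge\dots\ge0$ be its eigenvalues, and put
\begin{align*}
y(n_1,n_2;n_3)&=\sum_{j\ge1}(\lambda_j/\lambda_0)^{n_3},\\
t(n_1,n_2;n_3)&=2\log Z(n_1,n_2,n_3)-\log Z(n_1,n_2,2n_3)\ge0,\\
D(n)&=8\log Z(n,n,n)-\log Z(2n,2n,2n).
\end{align*}
Then
\begin{equation}\label{e:D}
D(n)=4t(n,n;n)+2t(n,2n;n)+t(2n,2n;n).
\end{equation}
Multiplying $Z$ by a constant to the power $V$ does not change $t$ or $D$.

\begin{proposition}\label{p:crit}
Suppose that $D(L)\le10^{-3}e^{-\sigma L}$ with $\sigma L\ge1$. Then $\mu_\Lambda$ converges along cubic tori to a measure $\mu$, and the following hold.

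(1) The bound in Theorem~\ref{main}(2) holds with rate $\sigma$.

(2) If $\Lambda$ has side $4L$ and $\cF$ is supported in a cube of side $3L$, then
\[
|\E_{\mu_\Lambda}\cF-\E_\mu\cF|\le C\|\cF\|_\infty e^{-\sigma L}.
\]

(3) If $\cF$ is real and supported in the plane $x_3=0$, then its covariance with its translate by $te_3$ equals $\int_0^1\lambda^t\,\dif\rho(\lambda)$ for $t\ge0$, with a positive measure $\rho$.
\end{proposition}

\begin{proof}
{\bf Step 1. Doubling.}
Fix a cross-section. Then $t(n)=2\log(1+y(n))-\log(1+y(2n))$, and $y(2n)\le\min(y(n),y(n)^2)$. Hence $y(n)\le e^{t(n)}-1$, and
\begin{equation}\label{e:sq}
t(n_1,n_2;2n)\le8\,t(n_1,n_2;n)^2\qquad\text{if } t(n_1,n_2;n)\le1 .
\end{equation}
Moreover
\begin{equation}\label{e:rect}
t(2n_1,n_2;n_3)\le2t(n_1,n_2;n_3)+t(n_2,2n_3;n_1),
\end{equation}
because the right side minus the left side equals $2t(n_2,n_3;n_1)$.

Let $D=D(n)\le10^{-3}$. Starting from $t(2n,2n;n)\le D$, and using \eqref{e:sq} and \eqref{e:rect} in turn, we get
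\begin{gather*}
t(2n,2n;2n)\le8D^2,\qquad t(4n,2n;n)\le3D,\qquad t(4n,2n;2n)\le72D^2,\\
t(4n,4n;n)\le7D,\qquad t(4n,4n;2n)\le392D^2 .
\end{gather*}
So $D(2n)\le568D^2$ by \eqref{e:D}. By induction, $D(n)\le e^{-\sigma n}/568$ for all $n=2^jL$. For these $n$ we obtain $y(n,n;n)\le e^{-\sigma n}$, and therefore
\begin{equation}\label{e:gapT}
\lambda_1/\lambda_0\le e^{-\sigma}\qquad\text{on the $n\times n$ slice.}
\end{equation}

{\bf Step 2. Other tori.}
Since $\cT\ge0$, the quantity $V^{-1}\log Z$ is non-increasing in each side. Let $f$ be its infimum, and put $g=\log Z-fV\ge0$. For $n=2^jL$,
\[
g(n,n,n)=\sum_{i\ge0}8^{-i-1}D(2^in)\le e^{-\sigma n}.
\]
Letting $n_3\to\infty$ shows that $\log\lambda_0\ge fn_1n_2$. Hence, for $n_1,n_2\in[4n,8n]$,
\begin{equation}\label{e:y}
\log\big(1+y(n_1,n_2;n)\big)\le g(n_1,n_2,n)\le64\,e^{-\sigma n}.
\end{equation}

{\bf Step 3. Observables.}
Normalize $\lambda_0=1$, and let $\psi_0$ be the top eigenvector. An observable $\cF$ supported in a slab of $d$ steps defines an operator $\hat\cF$ whose kernel is dominated by that of $\|\cF\|_\infty\cT^d$. Thus $\|\hat\cF\|\le\|\cF\|_\infty$.

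Let $n=2^jL$. Suppose that $\cF$ is supported in a cube of side $3n$, and that all sides of $\Lambda$ lie in $[4n,8n]$. Then
\[
\E_{\mu_\Lambda}\cF=\Tr(\hat\cF\cT^{n_3-3n})/\Tr\cT^{n_3}.
\]
By \eqref{e:y} this differs by at most $C\|\cF\|_\infty e^{-\sigma n}$ from $\ip{\psi_0,\hat\cF\psi_0}$, which does not depend on $n_3$. Changing one side at a time, we see that any two such tori give the same expectation up to $C\|\cF\|_\infty e^{-\sigma n}$. Summing over $j$ proves the convergence and (2).

Consequently, $\Cov_\mu(\cF,\cF')$ is the limit of $\ip{\psi_0,\hat\cF(\cT^d-\Pi)\hat\cF'\psi_0}$ along the slices in \eqref{e:gapT}, where $\Pi$ is the projection on $\psi_0$. This gives (1). It also gives (3), since limits of moment sequences on $[0,1]$ are moment sequences.
\end{proof}

\section{The dual photon}\label{s:dual}

For the upper bound on the mass we need sources. For complex numbers $s=(s_p)$ let
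\[
Z_\Lambda(s)=Z_\Lambda\,\E_{\mu_\Lambda}\prod_p(1+s_pB_p).
\]
We always assume $\|s\|_\infty\le\eta/\beta$. For the lower bound on the mass the reader may take $s=0$.

\subsection{Integrating out the $W$ bosons}

Every Higgs field can be gauge transformed to $\Phi\equiv X$. This gives
\[
Z_\Lambda(s)=c_1^V\int\prod_p(1+s_pB_p)\,w(Q_p)\prod_e\nu(\dif Q_e),
\]
where $\nu$ is the probability measure proportional to $e^{-\kappa|QXQ^{-1}-X|^2}\dif Q$, and $c_1$ does not depend on $\Lambda$.

Write $Q=e^\theta u$, where $e^\theta$ is the point of $T$ nearest to $Q$. It is unique almost surely. The measure $\nu$ is invariant under left and right multiplication by $T$ and under the Chevalley involution. Therefore $e^\theta$ is Haar distributed and independent of $u$, and the law of $u$ is invariant under conjugation by $T$ and under the involution. Since $X$ is regular, $\dist(u,1)\le C|QXQ^{-1}-X|$. So $\sqrt\kappa\,\dist(u,1)$ has sub-Gaussian tails, uniformly in $\kappa$.

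Let $F_p$ be the oriented sum of the $\theta_e$ around $p$. For a set $Y$ of plaquettes put
\[
f_p=(1+s_pB_p)\frac{w(Q_p)}{w(e^{F_p})}-1,\qquad K_Y(\theta)=\E_u\prod_{p\in Y}f_p .
\]
Then
\begin{equation}\label{e:ZK}
Z_\Lambda(s)=c_1^V\int\prod_pw(e^{F_p})\sum_YK_Y(\theta)\,\dif\theta .
\end{equation}
The function $K_Y$ is invariant under $T$-valued gauge transformations. It factorizes over the components of $Y$, where two plaquettes are adjacent if they share an edge. For $s=0$ it is real and even.

Call $Y$ \emph{admissible} if each of its linked components has at most $\beta^3$ plaquettes.

\begin{lemma}\label{l:W}
For admissible $Y$ there are trigonometric polynomials $\tilde K_Y$ in the plaquette variables $F$ with the following properties.

(1) $\tilde K_Y$ factorizes over the linked components of $Y$. It is translation covariant and does not depend on the sides of $\Lambda$. It is affine in each $s_p$ with $p\in Y$, and does not depend on the other sources. For $s=0$ it is real and even.

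(2) If $Y$ is linked, then $\tilde K_Y$ depends only on a set $\bar Y$ of at most $C\beta^9$ plaquettes within distance $2\beta^3$ of $Y$, and for complex $F$
\begin{equation}\label{e:type}
|\tilde K_Y(F)|\le\eta^{|Y|}\exp\Big(C\beta^{10}\max_{p\in\bar Y}|\mathrm{Im}\,F_p|\Big).
\end{equation}

(3) Define $Z'_\Lambda(s)$ by \eqref{e:ZK}, with $\sum_YK_Y$ replaced by $\sum_{Y\,\mathrm{admissible}}\tilde K_Y$. If $\|s\|_\infty\le L^{-4}$, then
\[
Z_\Lambda(s)=Z'_\Lambda(s)+\Neg\,Z_\Lambda .
\]
\end{lemma}

\begin{proof}
{\bf Step 1. Analytic bounds.}
Suppose that $|\mathrm{Im}\,\theta_e|\le c/\beta$ for all $e$. Move each $u_e$ to $1$ along a geodesic. Then $Q_p$ stays in the domain of Lemma~\ref{l:w}, and so
\[
|f_p|\le(1+C|s_p|)\exp\Big(C\beta\sum_{e\in p}\dist(u_e,1)\Big)-1 .
\]
Hence $\|f_p\|_{L^{13}}\le C(\beta\kappa^{-1/2}+|s_p|)\le C\eta/\beta$. The plaquettes can be split into $13$ classes so that no two plaquettes in one class share an edge. H\"older's inequality then gives $|K_Y|\le(C\eta/\beta)^{|Y|}$ in this strip.

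{\bf Step 2. Approximation.}
Use a basis of $\Gamma$ as coordinates on $T$. In every coordinate of every $\theta_e$, convolve $K_Y$ with the de la Vall\'ee Poussin kernel of order $\lceil\beta^4\rceil$. This kernel is even and has $L^1$ norm at most $3$. It preserves the frequencies up to its order, and removes those above twice its order.

Call the result $\tilde K_Y$. It keeps the factorization and the symmetries of $K_Y$. At most $4r|Y|$ coordinates are involved, and by Step~1 the Fourier coefficients in each of them decay at rate $c/\beta$. Thus, for real $\theta$,
\begin{equation}\label{e:approx}
|\tilde K_Y|\le\eta^{|Y|},\qquad|\tilde K_Y-K_Y|\le e^{-c\beta^3}\eta^{|Y|}.
\end{equation}

Let $Y$ be connected through shared edges, with $|Y|\le\beta^3$. In the axial gauge of the smallest box containing $Y$, each $\theta_e$ is a signed sum of at most $C|Y|$ plaquette variables of the box. By gauge invariance we may substitute these sums. This defines $\tilde K_Y(F)$ for arbitrary $F$.

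A trigonometric polynomial of degree $n$ in one variable grows at most by a factor $e^{Cn|y|}$ when that variable is shifted by $iy$. So $|\tilde K_Y(F)|\le\eta^{|Y|}\exp(C\beta^4|Y|^2\max|\mathrm{Im}\,F|)$. Multiplying over components proves (1) and (2).

{\bf Step 3. Comparison.}
For real $\theta$, both sums over $Y$ in (3) are polymer partition functions whose polymers are linked sets. The activities are $K_Y$ and $\tilde K_Y\mathbf 1_{|Y|\le\beta^3}$. By \eqref{e:approx} they differ by at most $e^{-c\beta^3}(e\eta)^{|Y|}$. By Lemma~\ref{l:KP}, the logarithms of the two sums differ by $\Neg$.

Moreover, $\log\sum_YK_Y$ is holomorphic and bounded by $V$ for $\|s\|_\infty\le\eta/\beta$. By the Schwarz lemma it differs by at most $1$ from its value at $s=0$ when $\|s\|_\infty\le L^{-4}$. At $s=0$ the integrand in \eqref{e:ZK} is positive. Integrating over $\theta$ gives (3).
\end{proof}

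\subsection{Monopoles and duality}

Let $P=1+\Delta/12$ be the lazy random walk on $\Lambda^*$, so that $0\le P\le1$. Put
\[
S=P^\ell,\qquad\cC=\frac1{12}\sum_{k=0}^{2\ell-1}P^k,\qquad\text{so that}\quad(-\Delta)\cC=1-S^2 .
\]
The operator $S$ also acts componentwise on one-forms, and it commutes with $\nabla$. We have $0\le\nabla\cC\nabla^*\le1$. So there is a real centered $\ft$-valued Gaussian one-form $\xi$ with covariance $\beta^{-1}(1-\nabla\cC\nabla^*)$. This covariance has range at most $2\ell+1$.

Let $\Omega$ be the space of maps $\varphi:\Z^3\to\ft$ such that
\[
\varphi(x+L_ie_i)=\varphi(x)+k_i\qquad\text{for some }k=(k_1,k_2,k_3)\in(\Gamma^*)^3,
\]
taken modulo constants in $\Gamma^*$. We call $k$ the \emph{winding}. In each winding sector, $\dif\varphi$ is Lebesgue measure, normalized so that $\ft/\Gamma^*$ has volume one. We call $\varphi$ the \emph{dual photon}, and we always write
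\[
\phi=S\varphi .
\]

\begin{lemma}\label{l:duality}
We have $Z'_\Lambda(s)=c_1^V\int_\Omega e^{-|\nabla\varphi|^2/2\beta}\,\Xi_s(\phi)\,\dif\varphi$, where
\[
\Xi_s(\phi)=\sum_{q:\Lambda^*\to\Gamma}\ \sum_{Y\,\mathrm{admissible}}e^{-\frac\beta2\ip{q,\cC q}+i\ip{q,\phi}}\;\E_\xi\,\tilde K_Y\Big(\xi+\nabla\cC q-\frac i\beta\nabla\phi\Big).
\]
\end{lemma}

\begin{proof}
By linearity it is enough to treat a monomial $e^{i\ip{J,F}}$ in place of $\sum_Y\tilde K_Y$. Insert \eqref{e:wF} and integrate over $\theta$. The result is $\sum_ne^{-|n-J|^2/2\beta}$, summed over the closed $\Gamma^*$-valued one-forms $n$ on $\Lambda^*$. These forms are the gradients of the $\Gamma^*$-valued elements of $\Omega$. By Poisson summation the sum equals
\[
e^{-|J|^2/2\beta}\sum_q\int_\Omega e^{-|\nabla\varphi|^2/2\beta}\,e^{\ip{J,\nabla\varphi}/\beta+i\ip{q,\varphi}}\,\dif\varphi .
\]

Put $h=\nabla^*J/\beta+iq$. We claim that one may replace $\varphi$ by $\phi$ in the second exponential at the cost of a factor $e^{\frac\beta2\ip{h,\cC h}}$. If $\sum_xq_x\ne0$, both integrals vanish by integration over the constant mode. Otherwise, write $\varphi$ in each sector as a linear function plus a periodic one. The operator $S$ fixes linear functions, and the periodic part is Gaussian with covariance $\beta(-\Delta)^{-1}=\beta\cC+\beta S^2(-\Delta)^{-1}$ on functions of mean zero. This proves the claim. Finally,
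\[
e^{-|J|^2/2\beta}e^{\frac\beta2\ip{h,\cC h}}=e^{-\frac\beta2\ip{q,\cC q}}\,\E_\xi\,e^{i\ip{J,\xi+\nabla\cC q}} .
\]
The sum over $q$ converges absolutely because $\cC\ge1/12$.
\end{proof}

Call $q$ \emph{elementary} if it is supported at one point and its value there lies in $\cR$. Since $P^k(0,0)\le Ck^{-3/2}$, we have $g_0-C\ell^{-1/2}\le\cC(0,0)\le g_0$. So an elementary charge has weight
\[
z':=e^{-\beta\varrho^2\cC(0,0)/2}=z\big(1+O(\beta^{-19})\big).
\]
All other configurations are exponentially rarer.

\begin{lemma}\label{l:energy}
If $q\ne0$ is not elementary, then $e^{-\frac\beta2\ip{q,\cC q}}\le z\,e^{-c\beta|q|^2}$.
\end{lemma}

\begin{proof}
Since $\ip{q,\cC q}\ge|q|^2/12$, it suffices to show that $\ip{q,\cC q}\ge(1+c)\varrho^2g_0$. If the support has one point, this holds because $\Gamma$ is discrete. If it has at least four points, then $\ip{q,\cC q}\ge\varrho^2/3$.

The off-diagonal entries of $\cC$ lie in $[0,g_1]$, where $g_1=g_0-\frac16=0.0860\ldots$ is the Green function at a neighbor of the origin. For two points we therefore get $\ip{q,\cC q}\ge\varrho^2(\frac13-o(1))$.

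For three points, the off-diagonal part of the $3\times3$ matrix has non-negative entries. So its largest eigenvalue is at least the modulus of its smallest one. The squares of its eigenvalues sum to at most $6g_1^2$, and hence the smallest eigenvalue is at least $-\sqrt3g_1$. This gives $\ip{q,\cC q}\ge3\varrho^2(g_0-\sqrt3g_1-o(1))\ge0.3\,\varrho^2$.
\end{proof}

\subsection{The effective action}

A polymer is now a pair $\gamma=(Y,q)$, with $Y$ admissible, whose support $Y\cup\supp q$ is non-empty and linked. Its size is $|\gamma|=|Y|+|q|^2/\varrho^2$. Its activity $\zeta_\gamma(\phi)$ is the term $(Y,q)$ of the sum in Lemma~\ref{l:duality}. Because $\cC$ and the covariance of $\xi$ have finite range, $\Xi_s$ is the corresponding polymer partition function.

Fix a smooth odd map $\tau:\ft\to\ft$ with $\tau(y)=y$ for $|y|\le\delta$, with $|\tau|\le2\delta$, and with derivatives of order $j$ bounded by $C\delta^{1-j}$ for $j\le3$. Define $\zeta^\circ_\gamma$ and $\Xi_s^\circ$ by replacing each $\nabla_e\phi$ by $\tau(\nabla_e\phi)$ in the argument of $\tilde K_Y$. By \eqref{e:type},
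\begin{equation}\label{e:maj}
|\zeta_\gamma^\circ|\le\bar\zeta_\gamma:=(2\eta)^{|Y|}e^{-\frac\beta2\ip{q,\cC q}}.
\end{equation}
By Cauchy's estimate on discs of radius $\delta$, every partial derivative of $\zeta_\gamma^\circ$ of order at most three, in the variables $\nabla_e\phi$ and $\phi_x$, is bounded by $C(|\gamma|/\delta)^3\bar\zeta_\gamma$.

\begin{lemma}\label{l:eff}
For $\|s\|_\infty\le L^{-4}$, uniformly in $\phi$,
\[
\Xi_s^\circ(\phi)=\exp\Big(|\cR|z'V-U(\nabla\phi)-W(\phi)+\cJ_s(\phi)+\Neg\Big),
\]
where $\cJ_0=0$, $|\cJ_s|\le1$, and
\[
U=\sum_xU_x(\nabla\phi),\qquad W=\sum_x\big(z'\cV(\phi_x)+W_x(\phi)\big).
\]
The functions $U_x$ and $W_x$ are smooth, real and even. They are translates of fixed functions, independent of $\Lambda$, of the fields within distance $R$ of $x$. Each $W_x$ is invariant under constant shifts in $\Gamma^*$. All partial derivatives of $U_x$ and of $W_x/z$ of order at most three, including order zero, are bounded by $\eps$.
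\end{lemma}

\begin{proof}
Call a polymer \emph{bare} if $Y=\emptyset$ and $q$ is elementary. Lemma~\ref{l:energy} and the count of linked sets give, for every site $\mathsf x$,
\begin{equation}\label{e:sums}
\sum_{\gamma\ni\mathsf x}\bar\zeta_\gamma e^{5|\gamma|}\le\eps,\qquad
\sum_{\substack{\gamma\ni\mathsf x\text{ not bare}\\ q\ne0}}\bar\zeta_\gamma e^{5|\gamma|}\le\eps z .
\end{equation}
For the second sum, note that either $q$ is elementary and $Y\ne\emptyset$, or Lemma~\ref{l:energy} applies.

So Lemma~\ref{l:KP} expands $\log\Xi_s^\circ$. By \eqref{e:KP}, the terms with total size $\sum_i|\gamma_i|>\beta^3$ contribute $\Neg$, and we discard them. The remaining terms have diameter less than $R$. We assign each of them to a nearby vertex in a translation covariant way.

First let $s=0$. The terms which consist of a single bare polymer sum to
\[
z'\sum_x\sum_{q\in\cR}e^{i\ip{q,\phi_x}}=|\cR|z'V-z'\sum_x\cV(\phi_x).
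\]
Let $-U_x$ be the sum of the terms assigned to $x$ in which no polymer carries a charge. Let $-W_x$ be the sum of all other terms assigned to $x$.

By \eqref{e:KP} and \eqref{e:sums}, the majorants of these terms sum to at most $\eps$ for $U_x$, and to at most $\eps z+|\cR|z'e^2(e^\eps-1)\le\eps z$ for $W_x$. Three derivatives cost at most a factor $C(\beta^3/\delta)^3$, which is absorbed in $\eps$.

Since $\tilde K_Y$ is real and even and $\xi$ is symmetric,
\[
\overline{\zeta^\circ_{(Y,q)}(\phi)}=\zeta^\circ_{(Y,-q)}(\phi)=\zeta^\circ_{(Y,q)}(-\phi).
\]
Hence $U_x$ and $W_x$ are real and even.

Finally, let $\cJ_s$ be the truncated series at $s$ minus the truncated series at $0$. The Schwarz lemma gives $|\cJ_s|\le1$, as in the proof of Lemma~\ref{l:W}.
\end{proof}

\subsection{Large fields}

Define
\[
H(\varphi)=\frac1{2\beta}|\nabla\varphi|^2+U(\nabla\phi)+W(\phi),
\]
and let $\PP$ be the probability measure on $\Omega$ proportional to $e^{-H}$. Let
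\[
\cG=\Big\{\varphi\in\ft^{\Lambda^*}:\ \frac1V\sum_x|\phi_x|^2\le\beta^{-11}\Big\}.
\]
This set embeds injectively in the zero winding sector of $\Omega$, and we also regard it as a subset of $\Omega$.

\begin{lemma}\label{l:loc}
For $k\ne0$, the winding equals $k$ with $\PP$-probability at most $e^{-c|k|^2L/\beta}$. Moreover $\PP(\cG)\ge1-e^{-\sqrt L}$.
\end{lemma}

\begin{proof}
Let $\PP^0$ be proportional to $e^{-H_0}$, where $H_0=H-W$. As a function of the one-form $\nabla\varphi$, $H_0$ is even and has Hessian at least $1/(2\beta)$.

In the sector $k$, the form $\nabla\varphi$ is an exact form plus a constant form $\omega_k$, with $|\omega_k|^2\ge cL|k|^2$. The function $H_0-|\omega_k|^2/4\beta$ is even and jointly convex in the exact form and in $k$, regarded as a real variable. By Pr\'ekopa's theorem the sector $k$ has $\PP^0$-probability at most $e^{-|\omega_k|^2/4\beta}$.

Condition on $k=0$. The spatial mean $\bar\phi$ is uniform on $\ft/\Gamma^*$, and independent of
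\[
\mathsf N=\Big(\frac1V\sum_x|\phi_x-\bar\phi|^2\Big)^{1/2}.
\]
By the Brascamp--Lieb inequality,
\[
\E^0\mathsf N^2\le C\beta V^{-1}\Tr\big(S^2(-\Delta)^{-1}\big)\le C\beta\ell^{-1/2}\le C\beta^{-19},
\]
where the trace is over functions of mean zero. By the Poincar\'e inequality, $\mathsf N$ is a $CL^{-1/2}$-Lipschitz function of $\nabla\varphi$. Hence $\mathsf N>\beta^{-6}$ has conditional probability at most $e^{-c\beta^{-13}L}$.

The event $\{k=0,\ \mathsf N\le\beta^{-9},\ \dist(\bar\phi,\Gamma^*)\le\beta^{-9}\}$ has $\PP^0$-probability at least $c\beta^{-9r}$. On it, $W\le C\beta^{-18}zV\le C\beta^{-15}L$ by \eqref{e:zV}. Therefore
\[
\frac{\dif\PP}{\dif\PP^0}\le e^{C\beta^{-15}L-W},\qquad\text{while}\quad W\ge-\eps L\ \text{ everywhere.}
\]
This proves the first claim. It also shows that $\PP(k=0,\mathsf N>\beta^{-6})\le e^{-c\beta^{-13}L}$.

Finally, suppose that $k=0$ and $\mathsf N\le\beta^{-6}$, but $\varphi\notin\cG$. Then $\dist(\bar\phi,\Gamma^*)^2\ge\frac12\beta^{-11}$. By \eqref{e:V}, $W\ge c\beta^{-11}zV\ge c\beta^{-8}L$. So this event has probability at most $e^{-c\beta^{-8}L}$. Since $L\ge e^{c\beta}$, the lemma follows.
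\end{proof}

For a dual edge $e$ put $\chi_e=\mathbf 1\{|\nabla_e\phi|>\delta\}\,e^{|\nabla_e\phi|/\delta}$.

\begin{lemma}\label{l:grad}
If $e_1,\dots,e_n$ are at mutual distances larger than $4\ell$, then $\E\prod_i\chi_{e_i}\le e^{-n\beta^4}$.
\end{lemma}

\begin{proof}
Let $t=\beta^{20}$, and let $v_1,\dots,v_n\in\ft$ be unit vectors. Then $t\sum_i\ip{v_i,\nabla_{e_i}\phi}=\ip{j,\nabla\varphi}$, where $j=t\sum_iv_iS\mathbf 1_{e_i}$. The summands have disjoint supports, so
\[
|j|^2\le Ct^2n\ell^{-3/2},\qquad\|j\|_1=tn .
\]

In each winding sector, shift $\varphi$ by $\psi=\beta(-\Delta)^{-1}\nabla^*j$. The first and second differences of the torus Green function are bounded by $C(1+|x|)^{-2}$ and $C(1+|x|)^{-3}$. Hence $\|\psi\|_1\le C\beta tnL$ and $\|\nabla\psi\|_1\le C\beta tn\log L$. By Lemma~\ref{l:eff}, the shift changes $U+W$ by at most
\[
\eps\|\nabla\psi\|_1+Cz\|\psi\|_1\le\eps tn .
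\]
Completing the square in the Gaussian part gives
\[
\E\big[e^{\ip{j,\nabla\varphi}}\,\big|\,k\big]\le\exp\big(\tfrac\beta2|j|^2+\eps tn+Ctn|k|/L\big).
\]
By Lemma~\ref{l:loc}, $\E\,e^{Ctn|k|/L}\le Ce^{C\beta t^2n^2/L^3}$. Also $n\le CL^3/\ell^3$. Altogether, $\E\,e^{\ip{j,\nabla\varphi}}\le C^n$.

Let each $v_i$ run over an orthonormal basis and its negatives. This gives $\E\prod_ie^{t|\nabla_{e_i}\phi|/\sqrt r}\le C^n$. To conclude, note that $\chi_e\le e^{-c\beta^{10}}e^{t|\nabla_e\phi|/\sqrt r}$.
\end{proof}

We can now remove the cutoff $\tau$.

\begin{proposition}\label{p:dual}
There is $c_2>0$, independent of $\Lambda$, such that for $\|s\|_\infty\le L^{-4}$
\[
Z_\Lambda(s)=c_2^V\Big(\int_\Omega e^{-H}\dif\varphi\Big)\Big(\E\,e^{\cJ_s}+\Neg\Big).
\]
\end{proposition}

\begin{proof}
In view of Lemmas~\ref{l:W}, \ref{l:duality} and \ref{l:eff}, it suffices to show that $\E|\Xi_s/\Xi_s^\circ-1|=\Neg$.

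Write $\zeta_\gamma=\zeta_\gamma^\circ+(\zeta_\gamma-\zeta_\gamma^\circ)$ and expand. By the last statement of Lemma~\ref{l:KP},
\[
|\Xi_s/\Xi_s^\circ-1|\le\sum\prod_\gamma e^{|\gamma|}|\zeta_\gamma-\zeta_\gamma^\circ|,
\]
where the sum is over non-empty compatible collections.

Let $Y_1,\dots,Y_j$ be the linked components of the plaquette set of $\gamma$, and put $G_i=\sum_{e\in\bar Y_i}\chi_e$. If all the $G_i$ vanish, then $\zeta_\gamma=\zeta_\gamma^\circ$. Otherwise some $G_i$ is at least $1$, and $|\zeta_\gamma|\le\bar\zeta_\gamma\prod_i(1+G_i)$ by \eqref{e:type}. In both cases
\[
|\zeta_\gamma-\zeta_\gamma^\circ|\le3\bar\zeta_\gamma\Big(\prod_i(1+G_i)-1\Big).
\]

All the sets $\bar Y_i$ which occur in a compatible collection are more than $4\ell$ apart. By Lemma~\ref{l:grad}, a product of $n$ distinct $G_i$ has expectation at most $\mathsf p^n$, where $\mathsf p=C\beta^9e^{-\beta^4}$. Since $(1+\mathsf p)^j-1\le2^{|\gamma|}\mathsf p$, we get from \eqref{e:sums}
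\[
\E|\Xi_s/\Xi_s^\circ-1|\le\exp\Big(3\mathsf p\sum_\gamma(2e)^{|\gamma|}\bar\zeta_\gamma\Big)-1\le e^{C\mathsf pV}-1=\Neg.\qedhere
\]
\end{proof}

\section{Convexity and Langevin dynamics}\label{s:conv}

\subsection{A convex action}

The action $H$ is periodic, but by Lemma~\ref{l:loc} only one of its wells matters. We now modify it outside that well.

Let $\avg_x$ denote the average over the cube of radius $\ell_*$ centered at $x$, and put $N_x=\avg_x|\phi|^2$. Choose a smooth convex function $\Psi$ with
\[
\Psi=0\ \text{ on }[0,1/\beta],\qquad\Psi'=2a\ \text{ on }[2/\beta,\infty),\qquad|\Psi^{(j)}|\le C\beta^{j-1}\ \ (j=2,3).
\]
On periodic fields $\varphi\in\ft^{\Lambda^*}$ define
\[
\hat H=H+z\sum_x\Psi(N_x),\qquad\hat Z_\Lambda=\int e^{-\hat H}\dif\varphi .
\]
Let $\hat\PP$ be the corresponding probability measure. On $\cG$ we have $N_x\le C(L/\ell_*)^3\beta^{-11}\le C\beta^{-2}$. So $\hat H=H$ in a neighborhood of $\cG$.

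\begin{lemma}\label{l:hess}
Let $\mathcal H=\beta\Hess\hat H(\varphi)$.

(1) For all $\varphi$,
\[
(1-C/\beta)(-\Delta+m^2)\le\mathcal H\le C(-\Delta+m^2).
\]
For $\varphi\in\cG$ we also have $\mathcal H\le(1+C/\beta)(-\Delta+m^2)$.

(2) There is $m'=(1-C/\beta)m$ with the following property. If $\psi$ is an $m'$-Lipschitz function of one coordinate of $x$, then for all $\varphi$ and $f$
\[
\ip{e^\psi f,\mathcal He^{-\psi}f}\ge\beta^{-1}m^2|f|^2 .
\]
\end{lemma}

\begin{proof}
Write $\mathcal H=-\Delta+\nabla^*\mathcal A\nabla+\mathcal M$, where $\mathcal A$ comes from $U$, and $\mathcal M$ comes from $W$ and $\Psi$. The kernel $\mathcal A$ has range at most $3R$ and absolute row sums at most $\eps$. The kernel $\mathcal M$ has range at most $3\ell_*$.

Put $g=Sf$. The second derivative of $\Psi(N_x)$ in the direction $f$ is
\[
2\Psi'(N_x)\avg_x|g|^2+4\Psi''(N_x)\big(\avg_x\ip{\phi,g}\big)^2 .
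\]
It is non-negative. Since $N\Psi''(N)\le C$, it is at most $C\avg_x|g|^2$, even if $\phi$ and $g$ are replaced by their pointwise norms. So the matrix of norms of the entries of $\mathcal M$ has operator norm at most $C\beta z\le Cm^2$. On $\cG$ the term with $\Psi$ is absent, and $\Hess\cV\le a$. This proves both upper bounds.

For the lower bound, write the second derivative of $z'\sum_y\cV(\phi_y)$ as
\[
z'\sum_x\avg_x\Hess\cV(\phi)(g,g).
\]
If $N_x\ge2/\beta$, the term $x$ is at least $-2az\avg_x|g|^2$, while $z\Psi(N_x)$ contributes at least $4az\avg_x|g|^2$. If $N_x<2/\beta$, we use $\Hess\cV(y)\ge a-C\min(1,|y|^2)$. Splitting $g$ into its mean over the cube and a remainder, and applying the Poincar\'e inequality, we get
\[
\avg_x\big(\min(1,|\phi|^2)|g|^2\big)\le\frac4\beta\avg_x|g|^2+C\ell_*^2\avg_x|\nabla g|^2 .
\]
We now sum over $x$. We use $m\ell_*\le1/\beta$, $|\nabla g|\le|\nabla f|$ and $|g|^2\ge|f|^2-\ell|\nabla f|^2$. The terms $W_x$ contribute at most $\eps m^2|f|^2$. This gives
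\begin{equation}\label{e:M}
\ip{f,\mathcal Mf}\ge(1-C/\beta)m^2|f|^2-C\beta^{-2}|\nabla f|^2,
\end{equation}
and (1) follows.

For (2), a direct computation gives
\[
\ip{e^\psi f,-\Delta e^{-\psi}f}\ge|\nabla f|^2-2(\cosh m'-1)|f|^2 .
\]
Since $mR\le1$, the term with $\mathcal A$ is at most $\eps(|\nabla f|^2+m^2|f|^2)$ in absolute value. Since $\mathcal M$ is symmetric, conjugation multiplies its entries in the quadratic form by $\cosh(\psi_x-\psi_y)=1+O(\beta^{-2})$. This changes \eqref{e:M} by $O(\beta^{-2})m^2|f|^2$. The total is at least
\[
\big((1-C/\beta)m^2-2(\cosh m'-1)\big)|f|^2,
\]
and (2) follows by choosing the constant in $m'$ large.
\end{proof}

The measure $\hat\PP$ is even. By the Brascamp--Lieb inequality,
\[
\hat\E\,\frac1V\sum_x|\phi_x|^2\le C\beta\Big(\ell^{-1/2}+\frac1{m^2V}\Big)\le C\beta^{-19}.
\]
The square root of this spatial average is $V^{-1/2}$-Lipschitz in $\varphi$. By concentration, $\hat\PP(\cG^c)\le e^{-c\beta^{-12}m^2V}\le e^{-\sqrt L}$. Together with Lemma~\ref{l:loc} and Proposition~\ref{p:dual}, this proves
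\begin{equation}\label{e:rep}
Z_\Lambda(s)=c_2^V\hat Z_\Lambda\Big(\hat\E\,e^{\cJ_s}+\Neg\Big),\qquad\|s\|_\infty\le L^{-4}.
\end{equation}

\subsection{Finite size effects via the dynamics}

\begin{proposition}\label{p:fs}
Let $\Lambda$ have sides in $\{L,2L\}$, and let $\Lambda'$ be obtained by doubling one of its sides of length $L$. Then
\[
|\log\hat Z_{\Lambda'}-2\log\hat Z_\Lambda|\le L^Ce^{-m'L}.
\]
\end{proposition}

\begin{proof}
Say that the third side is doubled. Primes refer to $\Lambda'$, and $\bar x=x+Le_3$.

{\bf Step 1. Interpolation.}
For $\alpha\in[0,1]$ let
\[
H_\alpha=\alpha\hat H+(1-\alpha)\frac{m^2}{2\beta}|\varphi|^2 .
\]
Lemma~\ref{l:hess}(2) holds for $H_\alpha$ as well. For $\alpha=0$ the partition function is exactly a constant to the power $V$.

The difference $H_1-H_0$ of these two interpolating actions is the sum of the translates of a single even function $v$. This function depends on $\varphi$ within distance $2\ell_*$ of the origin. The second and third partial derivatives of $v$, and the third partial derivatives of $H_\alpha$, are bounded by $L^C$. By translation invariance,
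\[
\log\hat Z_{\Lambda'}-2\log\hat Z_\Lambda=2V\int_0^1(\E_\alpha v-\E'_\alpha v)\,\dif\alpha .
\]

{\bf Step 2. Comparison of generators.}
Fix $\alpha$. On the larger torus consider the Langevin dynamics
\[
\dif\varphi_t=-\partial H'_\alpha(\varphi_t)\,\dif t+\sqrt2\,\dif\mathfrak B_t .
\]
Let $\mathcal L'$ be its generator, and let $v_t(\varphi)$ be the expectation of $v(\varphi_t)$ for the initial condition $\varphi$. By uniform convexity, $v_t\to\E'_\alpha v$ as $t\to\infty$.

Let $\iota$ be the periodic extension from the smaller torus to the larger one, and let $\mathcal L$ be the generator on the smaller torus. The two drifts agree on periodic fields. So the chain rule gives
\[
\mathcal L(v_t\circ\iota)=(\mathcal L'v_t)\circ\iota+\sum_{x\in(\Lambda')^*}(\partial_x\cdot\partial_{\bar x}v_t)\circ\iota .
\]
The left side has mean zero under $\E_\alpha$. Integrating in $t$, we obtain
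\begin{equation}\label{e:gen}
\E_\alpha v-\E'_\alpha v=\int_0^\infty\sum_x\E_\alpha\big[(\partial_x\cdot\partial_{\bar x}v_t)\circ\iota\big]\,\dif t .
\end{equation}

{\bf Step 3. Derivatives of the flow.}
Let $J_{s,t}$ be the Jacobian of the flow from time $s$ to time $t$. It solves $\partial_tJ_{s,t}=-\Hess H'_\alpha(\varphi_t)J_{s,t}$. Apply Lemma~\ref{l:hess}(2) with $\psi(y)=m'\dist(y_3,x_3)$. With $\lambda=m^2/\beta^2$, this gives
\[
|J_{s,t}(y,x)|\le e^{-\lambda(t-s)-m'\dist(y_3,x_3)} .
\]
Let $f$ and $\bar f$ be coordinate vectors at $x$ and $\bar x$. The second derivative of $v_t$ in these directions is the expectation of
\[
\partial^2v(\varphi_t)\big[J_{0,t}f,J_{0,t}\bar f\big]-\int_0^t\Big\langle\partial v(\varphi_t),\,J_{s,t}\,\partial^3H'_\alpha(\varphi_s)\big[J_{0,s}f,J_{0,s}\bar f,\cdot\,\big]\Big\rangle\,\dif s .
\]

The tensors $\partial^2v$ and $\partial^3H'_\alpha$ have range at most $4\ell_*$, and $\dist(x_3,\bar x_3)=L$. So in each term the two Jacobians acting on $f$ and $\bar f$ produce a factor $e^{-m'(L-4\ell_*)}\le Ce^{-m'L}$.

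Since $v$ is even, $|\partial v(\varphi)|\le L^C|\varphi|$. By uniform convexity and It\^o's formula, the second moment of $|\varphi_t|$ is at most $L^C$ for all $t$ when the initial condition is distributed as in \eqref{e:gen}. The integrand in \eqref{e:gen} is therefore at most
\[
L^C(1+t)e^{-\lambda t}e^{-m'L}.
\]
As $\lambda\ge L^{-2}$, the proposition follows.
\end{proof}

\section{Mass gap}\label{s:gap}

\subsection{Lower bound}

\begin{proof}[Proof of Theorem~\ref{main}(1) and (2)]
By \eqref{e:D}, \eqref{e:rep} with $s=0$, and Proposition~\ref{p:fs},
\[
D(L)\le L^Ce^{-m'L}+\Neg .
\]
We have $\beta^2\le mL\le2\beta^2$ and $\log L\le C\beta$. Hence $D(L)\le10^{-3}e^{-\sigma L}$ with $\sigma=(1-C/\beta)m$. Proposition~\ref{p:crit} gives (1) and (2), and in particular $\mathfrak m(\beta,\kappa)\ge\sigma$.
\end{proof}

\subsection{The magnetic two-point function}

In this subsection $\Lambda$ is the cubic torus of side $4L$. We write $B(f)=\sum_pf_pB_p$.

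\begin{lemma}\label{l:two}
There is a number $\mathsf c_\beta\in[c,C]$ with the following property. Let $f,f'$ be real functions on the plaquettes, bounded by $1$, whose supports are at distance more than $2R$. Then
\[
\Cov_{\mu_\Lambda}\big(B(f),B(f')\big)=-\frac{\mathsf c_\beta}\beta\big\langle f,S^2\nabla(-\Delta+m^2)^{-1}\nabla^*f'\big\rangle+O(\beta^{-2})|f||f'|+\Neg .
\]
\end{lemma}

\begin{proof}
{\bf Step 1. Passing to the dual photon.}
Take $s=s_1f+s_2f'$ in \eqref{e:rep}, and differentiate at $s_1=s_2=0$. Cauchy's estimate controls the derivatives of the error term. Each term of $\cJ_s$ has diameter less than $R$, so $\partial_{s_1}\partial_{s_2}\cJ_s=0$. Put $o_p=\partial_{s_p}\cJ_s|_{s=0}$. Then
\[
\Cov_{\mu_\Lambda}\big(B(f),B(f')\big)=\widehat{\Cov}\big(o(f),o(f')\big)+\Neg ,
\]
where the covariance on the right is extended bilinearly to complex functions.

{\bf Step 2. The form of $o_p$.}
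The activities are affine in $s_p$, and \eqref{e:maj} holds for $\|s\|_\infty\le\eta/\beta$. So a derivative in $s_p$ costs at most a factor $\beta/\eta$. There are three kinds of terms in $o_p$.

The terms containing a charge have partial derivatives bounded, in total, by $z$ times a power of $\beta$.

The terms without charges, other than the single polymer $(\{p\},0)$, contain at least two plaquettes, counted with multiplicity. They are functions of $\nabla\phi$, and their partial derivatives are bounded in total by $\eps$.

For the single polymer, the proof of Lemma~\ref{l:W} shows that $\partial_{s_p}\tilde K_{\{p\}}$ equals
\[
\tfrac12\Tr\big(X(e^{F_p}-e^{-F_p})\big)=-\sum_\lambda\ip{\lambda,X}\sin\ip{\lambda,F_p}
\]
plus a trigonometric polynomial which satisfies \eqref{e:type} with $\eps$ in place of $\eta$. Here $\lambda$ runs over the weights of our matrix representation. Let $\mathsf v\le1/\beta$ be the variance of a component of $\xi_p$. After averaging over $\xi$, the displayed expression becomes
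\[
i\sum_\lambda e^{-\mathsf v|\lambda|^2/2}\ip{\lambda,X}\sinh\big(\ip{\lambda,\tau(\nabla_p\phi)}/\beta\big).
\]
We therefore write
\[
o_p=\frac i\beta\ip{X_\beta,\nabla_p\phi}+\tilde o_p,\qquad X_\beta=\sum_\lambda e^{-\mathsf v|\lambda|^2/2}\ip{\lambda,X}\lambda .
\]
Put $\mathsf c_\beta=|X_\beta|^2$. It lies in $[c,C]$, because the weights span $\ft$ and $X\ne0$.

The nonlinear part of the $\sinh$ term has derivative $O(\delta^2)$ when $|\nabla_p\phi|\le\delta$, and $O(1)$ otherwise. By concentration, the second case has $\hat\PP$-probability $\Neg$.

Now apply the Brascamp--Lieb inequality with $\mathcal B=(-\Delta+m^2)/2\beta$. For the functions of $\nabla\phi$ use $\nabla\mathcal B^{-1}\nabla^*\le2\beta$. For the charged terms use $\mathcal B^{-1}\le2\beta/m^2=2/(az)$. We obtain
\[
\widehat{\Var}\,\tilde o(f)\le\beta^{-10}|f|^2 .
\]
The linear part of $o(f)$ has variance at most $C|f|^2/\beta$. So $\tilde o$ contributes $O(\beta^{-2})|f||f'|$ to the covariance.

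{\bf Step 3. The linear part.}
By Lemma~\ref{l:hess}(1) and the bound on $\hat\PP(\cG^c)$, the Brascamp--Lieb and Cram\'er--Rao inequalities place the covariance matrix of $\varphi$ between the two matrices
\[
(1\pm C/\beta)\,\beta\,(-\Delta+m^2)^{-1}.
\]
The lemma follows by polarization.
\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
It remains to bound $\mathfrak m(\beta,\kappa)$ from above. Let $k=\lfloor1/m\rfloor$. For $x\in\Z^2$ and $t\in\Z$, let $B_{x,t}$ be the magnetic field on the horizontal plaquette with base point $(x,t)$. Define
\[
\mathsf g(t)=\sum_{x\in\Z^2}\Cov_\mu(B_{0,0},B_{x,t}),\qquad\mathsf G_j=\sum_{t,t'=1}^k\mathsf g(jk+t-t')\quad(j=2,3).
\]
The first sum converges by part (2) of the theorem.

{\bf Step 1. Computing $\mathsf G_j$.}
On the torus of side $4L$, let $f^{j}$ be the indicator of the horizontal plaquettes at heights $jk+1,\dots,jk+k$. Any two of the plaquettes involved fit in a cube of side $3L$. By Proposition~\ref{p:crit}(1) and (2),
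\[
\mathsf G_j=(4L)^{-2}\Cov_{\mu_\Lambda}\big(B(f^0),B(f^j)\big)+O(L^Ce^{-\sigma L}).
\]

The one-forms $f^j$ point in the third direction and depend only on the height. On such forms
\[
\nabla(-\Delta+m^2)^{-1}\nabla^*=1-m^2(-\Delta+m^2)^{-1}.
\]
In Lemma~\ref{l:two} the identity operator contributes nothing, since the supports are far apart. In the other term we may replace $S^2$ by $1$, at a cost of $O(m^2\ell)$ in operator norm.

The one-dimensional kernel of $m^2(-\Delta+m^2)^{-1}$ at a distance $t\le4k$ is $\frac m2e^{-mt}(1+O(1/\beta))$. Hence
\[
\mathsf G_j=\frac{\mathsf c_\beta}\beta\Big(\frac m2\,e^{-mjk}\sum_{t,t'=1}^ke^{-m(t-t')}+O(k/\beta)\Big).
\]
The main term in the bracket is of order $k$. Thus $\mathsf G_2>0$, and
\begin{equation}\label{e:ratio}
\mathsf G_3/\mathsf G_2=e^{-mk}\big(1+O(1/\beta)\big).
\end{equation}

{\bf Step 2. Spectral representation.}
Let $0<E<\mathfrak m(\beta,\kappa)$. Apply Proposition~\ref{p:crit}(3) to the local observable $n^{-1}\sum_{x\in[1,n]^2}B_{x,0}$. Its time correlation $\mathsf g_n(t)$ is the moment sequence of a positive measure on $[0,1]$.

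Since $\mathsf g_n(t)=O(e^{-Et})$, this measure is supported in $[0,e^{-E}]$. So $\mathsf g_n(t+k)\le e^{-Ek}\mathsf g_n(t)$ for all $t\ge0$. As $n\to\infty$ we have $\mathsf g_n(t)\to\mathsf g(t)$, and we conclude that $\mathsf G_3\le e^{-Ek}\mathsf G_2$.

Comparing with \eqref{e:ratio} gives $E\le m+C/(\beta k)\le(1+C/\beta)m$.
\end{proof}

\end{document}
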